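\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Exa}[Thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\ve}{\mathfrak{e}}
\newcommand{\gR}{\mathfrak{R}}
\newcommand{\gPol}{\mathfrak{Pol}}
\newcommand{\aPol}{\mathsf{Pol}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\sx}{\mathsf{x}}
\newcommand{\sr}{\mathsf{r}}
\newcommand{\sz}{\mathsf{z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
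\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\tF}{\widetilde{\mathcal{F}}}
\newcommand{\vZ}{\mathcal{Z}}
\newcommand{\sg}{\mathfrak{S}}
\newcommand{\eu}{\operatorname{eu}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Inv}{\operatorname{Inv}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\isoto}{\xrightarrow{\ \sim\ }}

\begin{document}

\title[$K$-theoretic realization of KLR algebras]
{$K$-theoretic realization of Khovanov-Lauda-Rouquier algebras
associated with symmetrizable Borcherds-Cartan data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a geometric realization of the Khovanov-Lauda-Rouquier algebra $R$ of an arbitrary symmetrizable Borcherds-Cartan matrix, for all homogeneous parameters and over every commutative ring. The twisted equivariant $K$-theory of the Steinberg-type variety of a quiver with an automorphism is the universal such algebra with its polynomial generators inverted. The algebra $R$ itself consists of the classes of the kernels which preserve polynomial complexes. With varieties in characteristic $p$, the construction extends to matrices which are symmetrizable only up to powers of $p$, and for a suitable $p$ it needs no automorphism in the finite and affine types.
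\end{abstract}

\maketitle

\section*{Introduction}

Khovanov-Lauda \cite{KL09,KL11} and Rouquier \cite{R08} attached to each symmetrizable Cartan datum a family of graded algebras $R(\alpha)$ whose projective modules categorify one half of the quantum group. Kang, Oh and Park \cite{KOP12} extended these algebras to symmetrizable Borcherds-Cartan matrices $\sA=(a_{ij})_{i,j\in I}$. Besides $\sA$, their algebras depend on two families of homogeneous polynomials $\cP_i(u,v)$ and $\cQ_{ij}(u,v)$.

For symmetric Cartan data, Varagnolo-Vasserot \cite{VV11} and Rouquier \cite{R12} identified $R(\alpha)$ with the equivariant Borel-Moore homology of a Steinberg-type variety. Kang, Kashiwara and Park \cite{KKP13} proved the corresponding theorem for quivers with loops. There $\sA$ is symmetric, the coefficients are complex, and $\cP_i$, $\cQ_{ij}$ are products of factors $\pm(u-v)+\hbar_a$. Later work has dealt with other coefficients \cite{Mak15}, other reductive groups \cite{Sau13}, weighted algebras \cite{Web19}, and the canonical basis when some $a_{ii}$ vanishes \cite{KKT25}. In all of these realizations the polynomial generators are first Chern classes. They therefore have a common degree, which is not the case in $R(\alpha)$ when $\sA$ is not symmetric.

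Lusztig treats non-symmetric quantum groups by means of quivers with an automorphism \cite{Lus93}. McNamara \cite{McN19} and Wu \cite{Wu26} applied his method to the Khovanov-Lauda-Rouquier algebra of the unfolded, symmetric, datum. This produces the non-symmetric quantum group and its canonical basis, but it does not produce the algebra $R(\alpha)$ of the non-symmetric datum.

The purpose of this paper is to remove the restrictions on $\sA$, on the homogeneous polynomials and on the coefficients. We keep the varieties of \cite{KKP13} and change the homology theory.

Here is a more precise account. Let $\sA$ be symmetrizable, with symmetrizer $(d_i)$. Unfolding $\sA$ gives a quiver with an automorphism $\sigma$, in which $i\in I$ becomes an orbit of $d_i$ vertices. Let $\tF_\alpha$ be the variety of representations together with a flag whose steps are such orbits, and let $\vZ_\alpha\subset\tF_\alpha\times\tF_\alpha$ be the Steinberg-type variety. We form the Grothendieck group of coherent sheaves on $\vZ_\alpha$ which are equivariant for the changes of basis at the vertices, for the linear substitutions of parallel arrows, and for $\sigma$. Taking the trace of $\sigma$ yields a convolution algebra $\gR(\alpha)$. The substitutions of arrows provide a base ring $\bH$, which turns out to be the universal ring over $\Z$ for the coefficients of $\cP_i$ and $\cQ_{ij}$. In Theorem~\ref{thm:main} and Theorem~\ref{thm:poly} we prove that
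$$R(\alpha)[(\sx_1\cdots\sx_m)^{-1}]\simeq\gR(\alpha)
\qquad\text{and}\qquad R(\alpha)\simeq\gR^+(\alpha).$$
Here $R(\alpha)$ is taken over $\bH$, and $\gR^+(\alpha)$ consists of the classes of the kernels which preserve polynomial complexes on $\tF_\alpha$. The grading comes from the action of the scalars. Consequently, every Khovanov-Lauda-Rouquier algebra of \cite{KL11,KOP12} is a base change of $\gR^+(\alpha)$ (Corollary~\ref{cor:all}).

Both theorems are proved for a larger class of matrices. Over $\bF_p$ the Frobenius twist lifts the Adams operation $\psi^p$, and so it suffices that $\sA$ be symmetrizable up to powers of $p$. This includes non-symmetrizable matrices. In each finite or affine type one can choose $p$ so that $\sigma$ is trivial, and then $\gR(\alpha)$ is ordinary equivariant $K$-theory. As an application, the graded simple modules of types $B$, $C$, $F$ in characteristic $2$, and of type $G_2$ in characteristic $3$, are the simple modules of a non-equivariant convolution algebra (Corollary~\ref{cor:modp}).

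For one vertex with one loop, Theorem~\ref{thm:main} is the theorem of Kazhdan-Lusztig and Ginzburg on the affine Hecke algebra of $GL_m$ \cite{KL87,CG97}. The comparison of two faithful polynomial representations follows \cite{CG97,VV11,KKP13}, and the twisted Grothendieck group is modelled on \cite[Chapter 11]{Lus93}. An algebraic relation between non-symmetric algebras at non-zero central characters and symmetric ones was found by Webster \cite{Web16}.

Three points are not settled here. We do not treat coefficients of positive degree in $\cP_i$ and $\cQ_{ij}$: the factors $u-v+\hbar_a$ of \cite{KKP13} are replaced by their multiplicative counterparts $u-hv$. We do not reach all non-symmetrizable matrices. Finally, $\gR^+(\alpha)$ is the image in $\gR(\alpha)$ of the Grothendieck ring of a monoidal subcategory, and we do not determine that Grothendieck ring itself.

\section{Khovanov-Lauda-Rouquier algebras}

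\subsection{Borcherds-Cartan matrices}

Since $R(\alpha)$ involves only finitely many indices, we let $I$ be a finite set, and we fix a total order on it. A {\em Borcherds-Cartan matrix} is an integer matrix $\sA=(a_{ij})_{i,j\in I}$ such that $a_{ii}\in\{2,0,-2,\ldots\}$, $a_{ij}\le0$ for $i\ne j$, and $a_{ij}=0$ if and only if $a_{ji}=0$. Put
$$g_{ii}=1-a_{ii}/2,\qquad g_{ij}=\gcd(a_{ij},a_{ji})\ge0\quad(i\ne j).$$
Let $b_{ij}=-a_{ij}/g_{ij}$ if $i\ne j$ and $a_{ij}\ne0$, and let $b_{ij}=1$ otherwise.

\begin{Def}
Let $p$ be either $1$ or a prime. The matrix $\sA$ is {\em $p$-symmetrizable} if there are positive integers $d_i$ $(i\in I)$, prime to $p$, such that $d_ia_{ij}/(d_ja_{ji})\in p^{\Z}$ whenever $a_{ij}\neq0$.
\end{Def}

Thus $1$-symmetrizable means symmetrizable, and a reader interested only in that case may take $p=1$ throughout. An indecomposable Cartan matrix of finite or affine type is $2$- or $3$-symmetrizable with all $d_i=1$. The matrix whose Dynkin diagram is a triangle with one double bond and two single bonds is $2$-symmetrizable but not symmetrizable.

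We fix $\sA$, $p$ and $(d_i)$, and put $d_{ij}=\operatorname{lcm}(d_i,d_j)$. Let $q_{ij}$ be the largest power of $p$ dividing $b_{ij}$. If $g_{ij}>0$, then $b_{ij}/q_{ij}$ and $b_{ji}/q_{ji}$ are coprime and their ratio is $d_j/d_i$. Hence
\begin{equation}\label{eq:b}
b_{ij}=q_{ij}\,d_{ij}/d_i\qquad\text{if }g_{ij}>0.
\end{equation}

Let $\bF=\Q$ if $p=1$, and $\bF=\bF_p$ otherwise. Let $\Gamma=\langle\sigma\rangle$ be cyclic of order $\operatorname{lcm}(d_i)_{i\in I}$. For a representation $U$ of $\Gamma$ over $\bF$, let $\tr(U)\in\C$ be the value at $\sigma$ of its character (its Brauer character if $p>1$). This defines a ring homomorphism from the representation ring of $\Gamma$ onto a subring $\fo$ of $\C$. It vanishes on representations induced from proper subgroups. Note that
$$\fo=\Z\qquad\text{if $p=1$ or if all $d_i=1$.}$$

\subsection{The algebras $R(\alpha)$}

Let $\bk$ be a commutative ring. For $i\le j$ choose
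\begin{equation}\label{eq:N}
\cN_{ij}(u,v)=\sum_{r=0}^{g_{ij}}c_{ij;r}\,u^{(g_{ij}-r)b_{ij}}v^{rb_{ji}}\in\bk[u,v],
\qquad c_{ij;0},\ c_{ij;g_{ij}}\in\bk^\times,
\end{equation}
and put $\cN_{ij}=1$ for $i>j$. Let $\ell_{ij}$ be the degree of $\cN_{ij}$ in $u$. We set
$$\cP_i=\cN_{ii},\qquad \cQ_{ij}(u,v)=\cN_{ij}(u,v)\,\cN_{ji}(v,u)\quad(i\ne j).$$
When $\sA$ is symmetrizable, these are exactly the homogeneous polynomials admitted in \cite{KOP12}.

Let $\alpha=\sum n_i\alpha_i$ with $n_i\in\Z_{\ge0}$, and put $m=\sum n_i$. Let $I^\alpha$ be the set of $\nu\in I^m$ in which each $i$ occurs $n_i$ times. The symmetric group $\sg_m=\langle s_1,\ldots,s_{m-1}\rangle$ acts on $I^\alpha$ by $(w\nu)_k=\nu_{w^{-1}(k)}$ and on polynomials by $w(x_k)=x_{w(k)}$. Put $\partial_tf=(s_tf-f)/(x_t-x_{t+1})$.

\begin{Def}[\cite{KOP12,KKP13}]
The {\em Khovanov-Lauda-Rouquier algebra} $R_\bk(\alpha)$ is generated over $\bk$ by orthogonal idempotents $\se(\nu)$ $(\nu\in I^\alpha)$ with sum $1$, elements $\sx_1,\ldots,\sx_m$ commuting with each other and with the $\se(\nu)$, and elements $\sr_1,\ldots,\sr_{m-1}$. The remaining relations are as follows, where $i=\nu_t$ and $j=\nu_{t+1}$:
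\begin{align*}
&\sr_t\se(\nu)=\se(s_t\nu)\sr_t,\qquad \sr_t\sr_s=\sr_s\sr_t\quad(|t-s|>1),\\
&(\sr_t\sx_k-\sx_{s_t(k)}\sr_t)\se(\nu)=\delta_{ij}(\delta_{k,t+1}-\delta_{k,t})\,\cP_i(\sx_t,\sx_{t+1})\se(\nu),\\
&\sr_t^2\se(\nu)=\begin{cases}
\bigl(\partial_t\cP_i(\sx_t,\sx_{t+1})\bigr)\sr_t\se(\nu)&\text{if }i=j,\\
\cQ_{ij}(\sx_t,\sx_{t+1})\se(\nu)&\text{if }i\ne j,\end{cases}\\
&(\sr_{t+1}\sr_t\sr_{t+1}-\sr_t\sr_{t+1}\sr_t)\se(\nu)=\begin{cases}
\overline{\cQ}\,\se(\nu)&\text{if }i=\nu_{t+2}\ne j,\\
(\overline{\cP}{}'\sr_t+\overline{\cP}{}''\sr_{t+1})\se(\nu)&\text{if }i=\nu_{t+2}=j,\\
0&\text{otherwise.}\end{cases}
\end{align*}
With $\rho_{kl}=\cP_i(\sx_{t+k},\sx_{t+l})/(\sx_{t+k}-\sx_{t+l})$, the coefficients in the last relation are the polynomials
\begin{gather*}
\overline{\cQ}=\rho_{02}\bigl(\cQ_{ij}(\sx_t,\sx_{t+1})-\cQ_{ij}(\sx_{t+2},\sx_{t+1})\bigr),\\
\overline{\cP}{}'=\rho_{02}\rho_{12}-\rho_{01}\rho_{12}-\rho_{02}\rho_{10},\qquad
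\overline{\cP}{}''=\rho_{01}\rho_{12}+\rho_{02}\rho_{21}-\rho_{01}\rho_{02}.
\end{gather*}
\end{Def}

If $p=1$, the algebra is graded by
\begin{equation}\label{eq:grading}
\deg\se(\nu)=0,\qquad\deg\sx_k\se(\nu)=2d_{\nu_k},\qquad
\deg\sr_t\se(\nu)=-d_{\nu_t}a_{\nu_t\nu_{t+1}}.
\end{equation}

Dividing $\sr_t\se(\nu)$ by $c_{\nu_t\nu_{t+1};0}$ whenever $\nu_t\le\nu_{t+1}$ divides each $\cN_{ij}$ $(i\le j)$ by $c_{ij;0}$. So we may and shall assume that $c_{ij;0}=1$. Consider the integral domain
$$\bH=\fo\,[\,c_{ij;r}\mid i\le j,\ 1\le r\le g_{ij}\,]\,[\,c_{ij;g_{ij}}^{-1}\mid i\le j\,],$$
in which the $c_{ij;r}$ are indeterminates, and write $R(\alpha)=R_\bH(\alpha)$. For every $\fo$-algebra $\bk$ and every choice of \eqref{eq:N}, the presentation gives
\begin{equation}\label{eq:basechange}
R_\bk(\alpha)\simeq\bk\otimes_\bH R(\alpha).
\end{equation}

\subsection{The polynomial representation}

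Let $S=\bH[x_1,\ldots,x_m]$ and $S^\pm=\bH[x_1^{\pm1},\ldots,x_m^{\pm1}]$, and let $\bK$ be their field of fractions. Put $\Delta=\prod_{k\ne l}(x_k-x_l)$.

\begin{Lem}\label{lem:interp}
Let $\xi=\sum_{w\in\sg_m}\phi_w\,w$ with $\phi_w\in\bK$, viewed as a map $S\to\bK$. Then $\Delta\phi_w$ lies in the $S$-span of $\xi(S)$. In particular, the map $\xi$ determines the $\phi_w$.
\end{Lem}

\begin{proof}
Expand $\Pi(X)=\prod_k\prod_{l\ne w(k)}(X_k-x_l)$ as $\sum_\mu\pi_\mu X^\mu$ with $\pi_\mu\in S$. Then
$\sum_\mu\pi_\mu\,\xi(x^\mu)=\sum_y\phi_y\,\Pi(x_{y(1)},\ldots,x_{y(m)})=\Delta\phi_w$.
\end{proof}

Let $\sg(\nu,\nu')=\{w\in\sg_m\mid w\nu'=\nu\}$. For each $w$ choose a reduced expression $s_{t_1}\cdots s_{t_n}$ and put $\sr_w=\sr_{t_1}\cdots\sr_{t_n}$. We also put
\begin{gather*}
\Inv(w)=\{(k,l)\mid k<l,\ w^{-1}(k)>w^{-1}(l)\},\\
\gamma_{\nu,w}=\prod_{(k,l)\in\Inv(w)}\frac{\cN_{\nu_k\nu_l}(x_k,x_l)}{(x_k-x_l)^{\delta_{\nu_k\nu_l}}}.
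\end{gather*}
The next proposition is essentially contained in \cite{KOP12}. We recall its proof, which does not use symmetrizability.

\begin{Prop}\label{prop:pol}\hfill
\begin{enumerate}[{\rm(i)}]
\item $R(\alpha)$ acts on $\aPol(\alpha)=\bigoplus_{\nu\in I^\alpha}S\,1_\nu$ as follows. The element $\se(\nu)$ is the projection onto $S1_\nu$, the element $\sx_k$ is multiplication by $x_k$, and
$$\sr_t(f\,1_{s_t\nu})=\begin{cases}
\cN_{\nu_t\nu_{t+1}}(x_t,x_{t+1})\,(s_tf)\,1_\nu&\text{if }\nu_t\ne\nu_{t+1},\\
\cN_{\nu_t\nu_{t+1}}(x_t,x_{t+1})\,(\partial_tf)\,1_\nu&\text{if }\nu_t=\nu_{t+1}.\end{cases}$$
\item For $w\in\sg(\nu,\nu')$, the element $\sr_w\se(\nu')$ acts as $\gamma_{\nu,w}\,w$ plus a $\bK$-linear combination of the $y\in\sg(\nu,\nu')$ with $y<w$ in the Bruhat order.
\item These elements form a basis of the left $S$-module $\se(\nu)R(\alpha)\se(\nu')$, and the action is faithful.
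\end{enumerate}
\end{Prop}

\begin{proof}
(i) All the relations are immediate, except the last one when $\nu_t=\nu_{t+2}$. We may take $t=1$. If $\nu$ begins with $(i,j,i)$ and $i\ne j$, put $D=\cN_{ij}(x_1,x_2)\cN_{ji}(x_2,x_3)\,s_1s_2s_1$. Expanding the products gives
$$\sr_1\sr_2\sr_1=\rho_{02}\bigl(D-\cQ_{ij}(x_1,x_2)\bigr),\qquad
\sr_2\sr_1\sr_2=\rho_{02}\bigl(D-\cQ_{ij}(x_3,x_2)\bigr).$$
If $\nu$ begins with $(i,i,i)$, put $D=-\rho_{01}\rho_{02}\rho_{12}\sum_{y\in\sg_3}\operatorname{sgn}(y)\,y$. Then $\sr_1\sr_2\sr_1=D-\overline{\cP}{}'\sr_1$ and $\sr_2\sr_1\sr_2=D+\overline{\cP}{}''\sr_2$.

(ii) This follows by induction on the length, since $s_tw>w$ implies $\Inv(s_tw)=\{(t,t+1)\}\sqcup s_t\Inv(w)$.

(iii) Modulo words with fewer factors $\sr$, the $\sr_t$ satisfy the braid relations, $\sr_t^2=0$ and $\sr_tf=(s_tf)\sr_t$. So the given elements span. By (ii) and Lemma~\ref{lem:interp}, they act by linearly independent operators.
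\end{proof}

It follows that $\sz=\sx_1\cdots\sx_m$ is central. The algebra $R(\alpha)[\sz^{-1}]$ contains $R(\alpha)$, has the same basis over $S^\pm$, and acts faithfully on $\bigoplus_\nu S^\pm1_\nu$.

\section{Geometric realization}

In this section we construct the convolution algebra $\gR(\alpha)$ and identify it with $R(\alpha)[\sz^{-1}]$. All schemes, groups and representations are defined over $\bF$.

\subsection{Quivers with an automorphism}

Consider the quiver with vertices $(i,a)$, where $i\in I$ and $a\in\Z/d_i$. For $i\le j$ and $a\in\Z/d_{ij}$, it has $g_{ij}$ arrows from $(j,a\bmod d_j)$ to $(i,a\bmod d_i)$. For $i=j$ these are loops. Let $V_{i,a}=\bF^{n_i}$ and $W_{ij,a}=\bF^{g_{ij}}$, and define
$$\E=\bigoplus_{i\le j}\ \bigoplus_{a\in\Z/d_{ij}}
\Hom\bigl(W_{ij,a}\otimes V_{j,a}^{[q_{ji}]},\ V_{i,a}^{[q_{ij}]}\bigr).$$
Here $V^{[q]}$ is the Frobenius twist of $V$, on which a matrix acts through the $q$-th powers of its entries. In particular $V^{[1]}=V$. Put
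$$G=\prod GL(V_{i,a}),\qquad H=\prod GL(W_{ij,a}).$$
We let $\sigma$ act on everything by the shift $a\mapsto a+1$, preserving the standard bases. Then $(G\times H)\rtimes\Gamma$ acts linearly on $\E$.

A {\em flag of type} $\nu\in I^\alpha$ is a chain $0=F_0\subset\cdots\subset F_m=\bigoplus V_{i,a}$ of graded subspaces such that $F_k/F_{k-1}$ has dimension $\delta_{i,\nu_k}$ at each vertex $(i,a)$. The variety $\F_\nu$ of these flags is the product of the complete flag varieties of the $V_{i,a}$. For $\beta\in\E$, we write $\beta F_k\subset F_l$ if each component of $\beta$ maps $W_{ij,a}\otimes(F_k\cap V_{j,a})^{[q_{ji}]}$ into $(F_l\cap V_{i,a})^{[q_{ij}]}$. Set
$$\tF_\nu=\{(\beta,F)\in\E\times\F_\nu\mid\beta F_k\subset F_{k-1}\text{ for all }k\},
\qquad\vZ_{\nu,\nu'}=\tF_\nu\times_\E\tF_{\nu'}.$$
Let $\tF_\alpha$ and $\vZ_\alpha$ be the corresponding disjoint unions. The group $(G\times H)\rtimes\Gamma$ acts on each piece. The variety $\tF_\nu$ is a vector bundle over $\F_\nu$ and is projective over $\E$. When $p=1$, these are among the varieties attached to our quiver in \cite{KKP13}, since distinct vertices of one orbit are not joined.

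Let $T\subset B\subset G$ be the subgroups of diagonal and of upper triangular matrices, and put $M=T\times H$. The following notation depends on $\nu$. If $k$ is the position of the $r$-th occurrence of $i$ in $\nu$, let $v_{k,a}$ be the $r$-th standard basis vector of $V_{i,a}$, and let $\varepsilon_{k,a}$ be its weight. For $w\in\sg(\nu,\nu')$, let $F^w\in\F_{\nu'}$ be the flag whose $k$-th term is spanned by the $v_{w(l),a}$ with $l\le k$. It is fixed by $M\rtimes\Gamma$.

We write $\E=\bigoplus_{k,l}\E_{kl}$ and $\operatorname{Lie}G=\bigoplus_{k,l}\g_{kl}$, where the summand $(k,l)$ consists of the matrix entries from the vectors $v_{l,\bullet}$ to the vectors $v_{k,\bullet}$. Thus $\E_{kl}=0$ unless $\nu_k\le\nu_l$, and $\g_{kl}=0$ unless $\nu_k=\nu_l$. The fiber of $\tF_{\nu'}$ over $F^w$ is
$$\ve_w=\bigoplus_{w^{-1}(k)<w^{-1}(l)}\E_{kl}.$$
For the identity element $e$ we write $\ve=\ve_e$, so that $\tF_\nu=G\times_B\ve$.

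\subsection{Twisted equivariant $K$-theory}

Let $L$ be one of the groups $G\times H$, $B\times H$, $M$, $H$, and let $X$ be a quasi-projective scheme with an action of $L\rtimes\Gamma$. We write $K^{L\rtimes\Gamma}(X)$ for the Grothendieck group of equivariant coherent sheaves. A class is {\em induced} if it is a direct image under the projection $\Gamma/\Gamma'\times X\to X$ for a proper subgroup $\Gamma'$ of $\Gamma$.

\begin{Def}
The {\em twisted $K$-group} of $X$ is
$$\cK^L(X)=\fo\otimes_{K^\Gamma(\pt)}\bigl(K^{L\rtimes\Gamma}(X)/\langle\text{induced classes}\rangle\bigr).$$
\end{Def}

This is a quotient of $K^{L\rtimes\Gamma}(X)$, and it equals $K^L(X)$ if $\Gamma$ is trivial. We shall use the following properties.
\begin{enumerate}[(K1)]
\item Proper direct image, flat inverse image and tensor product with an equivariant vector bundle are defined on $\cK^L$.
\item For $X'\subset X$ closed and invariant, the sequence
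$\cK^L(X')\to\cK^L(X)\to\cK^L(X\setminus X')\to0$ is exact.
\item For a representation $C$ of $L\rtimes\Gamma$, the $\cK^L(\pt)$-module $\cK^L(C)$ is free with basis $[\cO_C]$. The structure sheaf of a subrepresentation $C'$ has class $\eu(C/C')[\cO_C]$, where $\eu(C)=\sum_r(-1)^r[\Lambda^rC^*]$.
\item For a $(B\times H)\rtimes\Gamma$-scheme $Y$, restriction gives isomorphisms
$$\cK^{G\times H}(G\times_BY)\isoto\cK^{B\times H}(Y)\isoto\cK^M(Y),$$
compatible with the operations in (K1).
\end{enumerate}
For $K^{L\rtimes\Gamma}$ these are standard; see \cite{Tho87,Mer05} and \cite[Chapter 5]{CG97}. The second isomorphism in (K4) is homotopy invariance for $B/T$, which is a tower of affine bundles. Each property holds compatibly for $X$ and for all $\Gamma/\Gamma'\times X$. It therefore passes to $\cK^L$, because cokernels and tensor products are right exact.

Let $\eta_{ij,s,a}$ $(1\le s\le g_{ij})$ be the weights of $W_{ij,a}$. The characters of the diagonal torus of $M$ which are fixed by $\sigma$ form a free abelian group with basis
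$$x_k=\prod_{a\in\Z/d_{\nu_k}}\varepsilon_{k,a},\qquad h_{ij,s}=\prod_{a\in\Z/d_{ij}}\eta_{ij,s,a}.$$
We identify $(-1)^rc_{ij;r}$ with the $r$-th elementary symmetric function of the $h_{ij,s}$. Then
\begin{equation}\label{eq:factor}
\cN_{ij}(u,v)=\prod_{s=1}^{g_{ij}}\bigl(u^{b_{ij}}-h_{ij,s}\,v^{b_{ji}}\bigr)\qquad(i\le j).
\end{equation}
For a representation $U$ of $M\rtimes\Gamma$ with weight spaces $U_\lambda$, put
$$\ch U=\sum_{\sigma\lambda=\lambda}\tr(U_\lambda)\,\lambda.$$

\begin{Lem}\label{lem:point}
The map $\ch$ induces ring isomorphisms $\cK^M(\pt)\simeq S^\pm$ and $\cK^H(\pt)\simeq\bH$.
\end{Lem}

\begin{proof}
If $\lambda$ is fixed by $\sigma$ and $U$ is induced, then $U_\lambda$ is an induced representation of $\Gamma$. So $\ch$ is defined on $\cK^M(\pt)$. In $(U\otimes U')_\lambda$, the summands $U_\mu\otimes U'_{\mu'}$ with $\sigma\mu\ne\mu$ form a sum of induced representations of $\Gamma$. So $\ch$ is multiplicative.

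The group $M$ is a product of blocks $(GL_g)^{\Z/n}$, and $\sigma$ permutes the factors of each block cyclically. Choose a simple $GL_g$-module $U$ for each block, and let $\Gamma$ act on $U^{\boxtimes n}$ by permuting the factors. Call the tensor product $E$ of these modules over all blocks {\em special}. Every simple $M$-module whose isomorphism class is fixed by $\sigma$ is the restriction of a special module, and its endomorphism ring is $\bF$.

A simple module $E'$ over $M\rtimes\Gamma$ is semisimple over $M$, and $\Gamma$ permutes its isotypic components transitively. If there are several components, then $E'$ is induced. Otherwise $E'\simeq\Hom_M(E,E')\otimes E$ with $E$ special. Hence the special modules span $\cK^M(\pt)$ over $\fo$.

A weight basis of $U$ gives a basis of $U^{\boxtimes n}$ permuted by $\sigma$, whose fixed elements are the tensors $u\otimes\cdots\otimes u$. So $\ch U^{\boxtimes n}$ is the ordinary character of $U$, written in the variables $x_k$ or $h_{ij,s}$ of the block. The characters of the simple $GL_g$-modules form a $\Z$-basis of the symmetric Laurent polynomials. Thus $\ch$ maps the special modules bijectively to an $\fo$-basis of $S^\pm$. The assertion for $H$ is the case $m=0$.
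\end{proof}

The next computation is the source of the non-symmetric relations.

\begin{Lem}\label{lem:euler}
For $k\ne l$ we have
$$\eu(\E_{kl})=x_k^{-\ell_{\nu_k\nu_l}}\cN_{\nu_k\nu_l}(x_k,x_l),\qquad
\eu(\g_{kl})=(1-x_l/x_k)^{\delta_{\nu_k\nu_l}}.$$
\end{Lem}

\begin{proof}
By Lemma~\ref{lem:point} we may replace $M$ by its diagonal torus. Suppose that $C$ has a basis of $n$ weight vectors permuted cyclically by $\sigma$, and let $\mu$ be the product of their weights. For $0<r<n$, no $r$-element subset of $\Z/n$ is fixed by $\sigma$, so $\ch\Lambda^rC^*=0$. On $\Lambda^nC^*$, the element $\sigma$ acts by $(-1)^{n-1}$. Hence $\ch\eu(C)=1-\mu^{-1}$.

Let $i=\nu_k$ and $j=\nu_l$, with $i\le j$. Then $\E_{kl}$ is a direct sum of $g_{ij}$ such representations, with $n=d_{ij}$. By \eqref{eq:b}, the $s$-th one has
$$\mu=\prod_{a\in\Z/d_{ij}}\varepsilon_{k,a}^{q_{ij}}\,\varepsilon_{l,a}^{-q_{ji}}\,\eta_{ij,s,a}^{-1}
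=x_k^{b_{ij}}x_l^{-b_{ji}}h_{ij,s}^{-1}.$$
Since $\eu$ turns direct sums into products, the first formula follows from \eqref{eq:factor}. If $i>j$, both of its sides are $1$. If $i=j$, then $\g_{kl}$ is a single representation of the above kind, with $\mu=x_k/x_l$. Otherwise $\g_{kl}=0$.
\end{proof}

\subsection{The convolution algebra}

By a {\em kernel} we mean an object of the bounded derived category of $(G\times H)\rtimes\Gamma$-equivariant coherent sheaves on $\tF_\alpha\times\tF_\alpha$ whose cohomology is supported on $\vZ_\alpha$. Since $\tF_\alpha$ is smooth and is projective over $\E$, the kernels form a monoidal category under the convolution $\star$. This category acts on the equivariant derived category of $\tF_\alpha$, and its Grothendieck group is that of $\vZ_\alpha$ (cf.\ \cite[Section 5.2]{CG97}). By the projection formula, a convolution in which one factor is induced is again induced. We thus obtain an $\bH$-algebra and a module over it:
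$$\gR(\alpha)=\bigoplus_{\nu,\nu'\in I^\alpha}\cK^{G\times H}(\vZ_{\nu,\nu'}),\qquad
\gPol(\alpha)=\bigoplus_{\nu\in I^\alpha}\cK^{G\times H}(\tF_\nu).$$

Let $\cL_k$ be the line bundle $\bigotimes_a(F_k/F_{k-1})_{(\nu_k,a)}$ on $\F_\nu$, with $\sigma$ permuting the factors. We use the same symbol for its inverse images. By (K3), (K4) and Lemma~\ref{lem:point}, taking the derived fiber at $(0,F^e)$ gives
\begin{equation}\label{eq:gpol}
\gPol(\alpha)\simeq\bigoplus_{\nu}S^\pm1_\nu,\qquad[\cL_k]\mapsto x_k.
\end{equation}

Fix $\nu$ and $\nu'$. We have $\vZ_{\nu,\nu'}=G\times_BY$, where
$$Y=\{(\beta,F')\in\tF_{\nu'}\mid\beta\in\ve\}.$$
So (K4) identifies $\cK^{G\times H}(\vZ_{\nu,\nu'})$ with the $S^\pm$-module $\cK^M(Y)$. Let $\pi\colon Y\to\ve$ be the projection. The action of $\xi\in\cK^M(Y)$ is then given by
\begin{equation}\label{eq:action}
\xi\star f1_{\nu'}=\pi_*\bigl(\xi\cdot f(\cL_1,\ldots,\cL_m)\bigr)\in\cK^M(\ve)=S^\pm1_\nu,
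\end{equation}
where the $\cL_k$ come from $\F_{\nu'}$. This expression is $S^\pm$-linear in $\xi$.

For $w\in\sg(\nu,\nu')$, let $Y_w\subset Y$ be the inverse image of the orbit $BF^w$. Let $\zeta_w$ be the class of the structure sheaf of the closure of $Y_w$. We write $y\prec w$ if $y\ne w$ and $F^y$ lies in the closure of $BF^w$. This is a partial order on $\sg(\nu,\nu')$.

\begin{Lem}\label{lem:basis}\hfill
\begin{enumerate}[{\rm(i)}]
\item The class $\zeta_w$ acts as
$$\Bigl(\prod_{(k,l)\in\Inv(w)}\frac{\eu(\E_{kl})}{\eu(\g_{kl})}\Bigr)\,w$$
plus a $\bK$-linear combination of the $y\prec w$. The displayed coefficient is $\gamma_{\nu,w}$ times a Laurent monomial in $x_1,\ldots,x_m$.
\item The $\zeta_w$ form an $S^\pm$-basis of $\cK^M(Y)$, and $\gPol(\alpha)$ is a faithful $\gR(\alpha)$-module.
\end{enumerate}
\end{Lem}

\begin{proof}
The subgroup $U_w=1+\bigoplus_{(k,l)\in\Inv(w)}\g_{kl}$ of $B$ acts simply transitively on $BF^w$, and it preserves $\ve$. So $(u,\beta)\mapsto(u\beta,uF^w)$ is an isomorphism from $U_w\times(\ve\cap\ve_w)$ to $Y_w$. It identifies $Y_w$, equivariantly for $M\rtimes\Gamma$, with the representation
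\begin{equation}\label{eq:cell}
\bigoplus_{(k,l)\in\Inv(w)}\g_{kl}\ \oplus\bigoplus_{k<l,\ (k,l)\notin\Inv(w)}\E_{kl}.
\end{equation}
The origin corresponds to the point $o_w=(0,F^w)$.

Let $X\subset\F_{\nu'}$ be closed and invariant under $B\rtimes\Gamma$, and let $Y_X$ be its inverse image in $Y$. We claim that the $\zeta_w$ with $F^w\in X$ span $\cK^M(Y_X)$ over $S^\pm$. We argue by induction on the number of $B$-orbits in $X$. Choose an orbit $O\subset X$ of maximal dimension, and let $\Gamma'$ be its stabilizer in $\Gamma$. Each translate of $O$ is open in $X$. Let $Y'\subset Y_X$ be the inverse image of $\Gamma O$.

If $\Gamma'\ne\Gamma$, there is an equivariant map $Y'\to\Gamma/\Gamma'$. Its graph is a section of $\Gamma/\Gamma'\times Y'\to Y'$. Hence every class on $Y'$ is induced, and $\cK^M(Y')=0$.

If $\Gamma'=\Gamma$, the unique $T$-fixed flag in $O$ is fixed by $\sigma$. It therefore orders the standard bases of $V_{i,a}$ in the same way for all $a$, so it is $F^w$ for some $w\in\sg(\nu,\nu')$. Then $Y'=Y_w$, and the restriction of $\zeta_w$ generates $\cK^M(Y')$ by (K3). In both cases the claim follows from (K2) and the induction hypothesis.

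Now take for $X$ the closure of $BF^w$. By (K3), the class $\eu(Y_w)\zeta_w-[\cO_{o_w}]$ restricts to zero on $Y_w$. By (K2) and the claim,
$$\eu(Y_w)\,\zeta_w\in[\cO_{o_w}]+\sum_{y\prec w}S^\pm\zeta_y.$$
The fiber of $\cL_k$ at $F^w$ has class $x_{w(k)}$, and $\pi(o_w)=0$. So \eqref{eq:action} shows that $[\cO_{o_w}]$ acts as $\eu(\ve)\,w$. Moreover $\eu(Y_w)\ne0$ by Lemma~\ref{lem:euler}. By induction on $\prec$, the class $\zeta_w$ acts as $\eu(\ve)\eu(Y_w)^{-1}w$ plus a combination of the $y\prec w$. Now (i) follows from \eqref{eq:cell} and Lemma~\ref{lem:euler}.

The $\zeta_w$ span $\cK^M(Y)$ by the claim. By (i) and Lemma~\ref{lem:interp}, they act by linearly independent operators. This proves (ii).
\end{proof}

We now define the geometric generators. Let $e(\nu)$ and $\varkappa_k(\nu)$ be the classes of $\cO$ and of $\cL_k$ on the diagonal $\tF_\nu\subset\vZ_{\nu,\nu}$. For $1\le t<m$, let
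$$\vZ^t_\nu=\{(\beta,F,F')\in\vZ_{\nu,s_t\nu}\mid F_k=F'_k\text{ for }k\ne t,\ \beta F_{t+1}\subset F_{t-1}\}.$$
Put $\ell=\ell_{\nu_t\nu_{t+1}}$ and $\delta=\delta_{\nu_t\nu_{t+1}}$. Let $\tau_t(\nu)$ be the class of the kernel
\begin{equation}\label{eq:tau}
\bigl(\cL_t^{\,\ell}\boxtimes\cL_{t+1}^{-\delta}\bigr)\big|_{\vZ^t_\nu}.
\end{equation}
We have $\vZ^t_\nu=G\times_B(\ve'\times X_t)$, where $\ve'=\ve\cap\ve_{s_t}$ and $X_t$ is the closure of $BF^{s_t}$. Note that $\ve=\ve'\oplus\E_{t,t+1}$. The variety $X_t$ is a point if $\delta=0$, and a product of $d_{\nu_t}$ projective lines if $\delta=1$.

\begin{Prop}\label{prop:gens}
Under \eqref{eq:gpol}, the classes $e(\nu)$, $\varkappa_k(\nu)$ and $\tau_t(\nu)$ act as $\se(\nu)$, $\sx_k\se(\nu)$ and $\se(\nu)\sr_t$, respectively.
\end{Prop}

\begin{proof}
The first two assertions are clear from \eqref{eq:action}. The closure of $Y_{s_t}$ is $\ve'\times X_t$. So $\tau_t(\nu)$ acts by $f\mapsto x_t^\ell\,\bigl(\zeta_{s_t}\star(x_{t+1}^{-\delta}f)\bigr)$. Put
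$$\theta=\eu(\E_{t,t+1})=x_t^{-\ell}\cN_{\nu_t\nu_{t+1}}(x_t,x_{t+1}).$$

If $\delta=0$, then $s_t$ is minimal for $\prec$. By Lemma~\ref{lem:basis}, $\zeta_{s_t}$ acts as $\theta s_t$, as required.

If $\delta=1$, the only element $y\prec s_t$ is $e$. So $\zeta_{s_t}$ acts as $\theta(1-x_{t+1}/x_t)^{-1}s_t+\phi$ for some $\phi\in\bK$. The cohomology of $\cO_{X_t}$ is $\bF$, placed in degree $0$. Hence $\zeta_{s_t}\star1=[\cO_{\ve'}]=\theta$, which determines $\phi$. We obtain
$$\zeta_{s_t}\star f=\theta\,\frac{x_t\,s_tf-x_{t+1}f}{x_t-x_{t+1}}=\theta\,\partial_t(x_{t+1}f),$$
and the assertion follows.
\end{proof}

We come to the first of the two main theorems.

\begin{Thm}\label{thm:main}
Let $\sA$ be a $p$-symmetrizable Borcherds-Cartan matrix. There is a unique isomorphism of $\bH$-algebras
$$\Theta\colon R(\alpha)[\sz^{-1}]\isoto\gR(\alpha)$$
with $\Theta(\se(\nu))=e(\nu)$, $\Theta(\sx_k\se(\nu))=\varkappa_k(\nu)$ and $\Theta(\se(\nu)\sr_t)=\tau_t(\nu)$.
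\end{Thm}

\begin{proof}
Both algebras act faithfully on $\bigoplus_\nu S^\pm1_\nu$. The line bundle $(\cL_1\otimes\cdots\otimes\cL_m)^{-1}$ on the diagonal acts as $\sz^{-1}$. Together with Proposition~\ref{prop:gens}, this shows that $\Theta$ exists, is unique and is injective. It is also $S^\pm$-linear on the left.

For $w\in\sg(\nu,\nu')$, write $\Theta(\sr_w\se(\nu'))=\sum_yu_{wy}\zeta_y$ with $u_{wy}\in S^\pm$. Express the operators $\sr_w\se(\nu')$ and the operators $\zeta_w$ as $\bK$-linear combinations of the elements of $\sg(\nu,\nu')$. This gives two square matrices. The first is triangular for the Bruhat order and has determinant $\prod_w\gamma_{\nu,w}\neq0$, by Proposition~\ref{prop:pol}. The second is triangular for $\prec$ and has the same determinant up to a Laurent monomial, by Lemma~\ref{lem:basis}. Hence $\det(u_{wy})$ is a unit of $S^\pm$, and $\Theta$ is surjective.
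\end{proof}

\begin{Exa}
Let $\sA$ be of type $G_2$, with $a_{12}=-3$ and $a_{21}=-1$, so that $\cQ_{12}=u^3-hv$. For $p=1$ and $(d_1,d_2)=(1,3)$, our quiver is of type $D_4$ and $\sigma$ is the triality. For $p=3$ and $d_1=d_2=1$, the group $\Gamma$ is trivial and $\E\simeq\Hom(V_2,V_1^{[3]})$. Both choices give the same algebra over $\Z[h^{\pm1}]$.
\end{Exa}

\section{Polynomial kernels and graded modules}

The element $\sz$ kills every graded simple module when $m>0$. It is therefore important to recover $R(\alpha)$ itself from the geometry, and we do this now.

A character of $T$ is {\em polynomial} if it is a product of non-negative powers of the $\varepsilon_{k,a}$.

\begin{Def}
A bounded complex of equivariant coherent sheaves on $\tF_\alpha$ is {\em polynomial} if, for every $\nu$, all $T$-weights in the cohomology of its derived fiber at $(0,F^e)\in\tF_\nu$ are polynomial. A kernel is {\em polynomial} if convolution with it takes polynomial complexes to polynomial complexes. We denote by $\gR^+(\alpha)\subset\gR(\alpha)$ the set of classes of polynomial kernels.
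\end{Def}

The polynomial kernels form a thick monoidal subcategory, stable under tensor product with representations of $H\rtimes\Gamma$. So $\gR^+(\alpha)$ is an $\bH$-subalgebra. Under \eqref{eq:gpol}, the classes of polynomial complexes are exactly the elements of $\aPol(\alpha)=\bigoplus_\nu S1_\nu$.

\begin{Lem}\label{lem:polygens}
The classes $e(\nu)$, $\varkappa_k(\nu)$ and $\tau_t(\nu)$ lie in $\gR^+(\alpha)$.
\end{Lem}

\begin{proof}
Only the kernel \eqref{eq:tau} needs an argument. Let $\cM$ be a polynomial complex on $\tF_{s_t\nu}$, and let $\cM_0$ be its derived restriction to the zero section $\F_{s_t\nu}$. Factor the map $\ve'\times X_t\to\ve$ through $\ve'$, and use the Koszul resolution of $\ve'$ in $\ve=\ve'\oplus\E_{t,t+1}$. We find that the derived fiber at $(0,F^e)$ of the convolution of \eqref{eq:tau} with $\cM$ has the same $T$-weights as
$$\bigl(x_t^\ell\otimes\Lambda^\bullet\E_{t,t+1}^*\bigr)\otimes
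H^\bullet\bigl(X_t,\ \cL_{t+1}^{-\delta}\otimes\cM_0\bigr).$$

In the weights of $\E_{t,t+1}^*$, only the $\varepsilon_{t,a}$ occur with negative exponents. For each $a$ these exponents add up to $-\ell$, by \eqref{eq:b}. So the first factor has polynomial weights.

The cohomology sheaves of $\cM_0$ are $G$-equivariant vector bundles. They are filtered by tensor products of non-negative powers of the line bundles $(F_k/F_{k-1})_{(i,a)}$. This settles the case $\delta=0$.

If $\delta=1$, the K\"unneth formula reduces us to one projective line, that of the lines $N$ in a plane $P$. We must consider the bundle $N^{r}\otimes(P/N)^{s-1}$ with $r,s\ge0$. Its cohomology vanishes if $r=s$. Otherwise it has the weights of $(\det P)^{\min(r,s)}\otimes\operatorname{Sym}^{|r-s|-1}P$, which are polynomial.
\end{proof}

Suppose for a moment that $p=1$. The scalars $\mathbb{G}_m\subset G$ are central in $(G\times H)\rtimes\Gamma$ and act trivially on $\vZ_\alpha$. So every equivariant sheaf is the direct sum of its weight components. We give a sheaf of weight $n$ on $\vZ_{\nu,\nu'}$ the degree
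$$2n-\dim\tF_\nu+\dim\tF_{\nu'}.$$
This makes $\gR(\alpha)$ a graded algebra, with $\bH$ in degree $0$.

\begin{Thm}\label{thm:poly}
Let $\sA$ be a $p$-symmetrizable Borcherds-Cartan matrix. Then $\Theta$ restricts to an isomorphism $R(\alpha)\isoto\gR^+(\alpha)$, and
$$\gR^+(\alpha)=\{\xi\in\gR(\alpha)\mid\xi\star\aPol(\alpha)\subset\aPol(\alpha)\}.$$
If $p=1$, this isomorphism respects the grading \eqref{eq:grading}.
\end{Thm}

\begin{proof}
By Lemma~\ref{lem:polygens}, $\Theta(R(\alpha))$ is contained in $\gR^+(\alpha)$. By definition, $\gR^+(\alpha)$ preserves $\aPol(\alpha)$. In view of Theorem~\ref{thm:main}, it remains to show that an element of $R(\alpha)[\sz^{-1}]$ which preserves $\aPol(\alpha)$ lies in $R(\alpha)$. We first prove the following statement.

\smallskip
$(*)$ {\em Let $\xi=\sum_{w\in\sg(\nu,\nu')}f_w\sr_w\se(\nu')$ with $f_w\in S$. If $\xi(S1_{\nu'})\subset x_kS1_\nu$, then $x_k$ divides every $f_w$.}
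\smallskip

Discard the terms in which $x_k$ divides $f_w$; the hypothesis is unaffected. Suppose that some terms remain, and let $w$ be maximal among them in the Bruhat order. By Proposition~\ref{prop:pol}, the coefficient of $w$ in the operator $\xi$ is $f_w\gamma_{\nu,w}$. So Lemma~\ref{lem:interp} gives $f_w\cdot\Delta\gamma_{\nu,w}\in x_kS$. Now $\Delta\gamma_{\nu,w}$ is a product of polynomials $x_r-x_s$ and $\cN_{ij}(x_r,x_s)$ with $r\ne s$. None of these is divisible by $x_k$, since the two extreme coefficients in \eqref{eq:N} are units. As $x_kS$ is a prime ideal, $x_k$ divides $f_w$. This contradiction proves $(*)$.

Let $\xi\in\se(\nu)R(\alpha)[\sz^{-1}]\se(\nu')$ preserve $\aPol(\alpha)$. Choose a monomial $\mu\in S$ of minimal degree such that $\mu\xi\in R(\alpha)$. If $x_k$ divides $\mu$, then $(*)$ applies to $\mu\xi$ and contradicts the minimality. Hence $\mu=1$ and $\xi\in R(\alpha)$.

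Finally let $p=1$. The bundle $\cL_k$ has weight $d_{\nu_k}$, so $\varkappa_k(\nu)$ has degree $2d_{\nu_k}$. Put $i=\nu_t$ and $j=\nu_{t+1}$. Then $\tau_t(\nu)$ has weight $d_i(\ell_{ij}-\delta_{ij})$, and $\dim\tF_\nu-\dim\tF_{s_t\nu}=d_i\ell_{ij}-d_j\ell_{ji}$. So the degree of $\tau_t(\nu)$ is $d_i\ell_{ij}+d_j\ell_{ji}-2d_i\delta_{ij}=-d_ia_{ij}$.
\end{proof}

For $p=1$ we have $\fo=\Z$. Combining Theorem~\ref{thm:poly} with \eqref{eq:basechange}, we obtain the following.

\begin{Cor}\label{cor:all}
Let $\sA$ be a symmetrizable Borcherds-Cartan matrix, and take $p=1$. For every commutative ring $\bk$ and every choice of the homogeneous polynomials $\cP_i$, $\cQ_{ij}$ over $\bk$, there is a ring homomorphism $\bH\to\bk$ such that
$$R_\bk(\alpha)\simeq\bk\otimes_\bH\gR^+(\alpha)$$
as graded algebras, for all $\alpha$.
\end{Cor}

We close with a case in which the graded simple modules can be read off from $\vZ_\alpha$ without equivariance, twisting or polynomial kernels. For $1\le r\le n_i$, let $\sz_{i,r}$ be the central element whose component at $\se(\nu)$ is the $r$-th elementary symmetric function of the $\sx_k$ with $\nu_k=i$. Let $K(\vZ_\alpha)$ be the non-equivariant Grothendieck group of coherent sheaves, with its convolution product.

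\begin{Cor}\label{cor:modp}
Let $p$ be a prime such that $a_{ij}/a_{ji}\in p^\Z$ whenever $a_{ij}\ne0$, and take all $d_i=1$. Let $\bk$ be a field of characteristic $p$, and let $\cN_{ij}=(u^{b_{ij}}-v^{b_{ji}})^{g_{ij}}$ for $i\le j$. Then
$$\bk\otimes_\Z K(\vZ_\alpha)\simeq R_\bk(\alpha)/(\sz_{i,r}\mid i\in I,\ 1\le r\le n_i).$$
If $\sA$ is also symmetrizable, the simple modules of this algebra correspond bijectively to the graded simple $R_\bk(\alpha)$-modules up to shift.
\end{Cor}

\begin{proof}
We use the following theorem of Merkurjev \cite{Mer05}: if $L$ is a product of general linear groups acting on $X$, the forgetful map induces an isomorphism $\Z\otimes_{K^L(\pt)}K^L(X)\simeq K(X)$. Apply it to $L=G\times H$ and $X=\vZ_\alpha$. The forgetful map respects convolution. The class of $\Lambda^rV_i$ acts on $\gPol(\alpha)$ as $\sz_{i,r}$, and the augmentation of $\bH$ sets all $h_{ij,s}$ equal to $1$. By Theorem~\ref{thm:main},
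$$\bk\otimes_\Z K(\vZ_\alpha)\simeq R_\bk(\alpha)\big/\bigl(\sz_{i,r}-\tbinom{n_i}{r}\bigr).$$
There is no need to invert $\sz=\prod_i\sz_{i,n_i}$, since it equals $1$ in this quotient.

The $b_{ij}$ are powers of $p$, so $\cN_{ij}(u+1,v+1)=\cN_{ij}(u,v)$ over $\bk$. Hence $\sx_k\mapsto\sx_k+1$ defines an automorphism of $R_\bk(\alpha)$ fixing the other generators. It carries the ideal above to the ideal generated by the $\sz_{i,r}$, which proves the first assertion.

If $\sA$ is symmetrizable, the $\sz_{i,r}$ are central and homogeneous of positive degree. Since the grading of $R_\bk(\alpha)$ is bounded below, they kill every graded simple module. The quotient is a finite-dimensional graded algebra by Proposition~\ref{prop:pol}. For such an algebra, forgetting the grading is a bijection from the graded simple modules up to shift to the simple modules.
\end{proof}

\end{document}
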